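\documentclass[12pt,reqno]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\A}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\fQ}{\mathfrak Q}
\newcommand{\KK}{\mathbf K}
\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\TT}{\mathbb T}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\fr}{\mathrm{fr}}
\newcommand{\free}{\mathrm{free}}
\newcommand{\inter}{\mathrm{int}}
\newcommand{\tp}{\mathrm{top}}
\newcommand{\pt}{\mathrm{pt}}
\DeclareMathOperator{\an}{an}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Aut}{Aut}
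\DeclareMathOperator{\CAR}{CAR}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}
\title{Anomalies in every even dimension via eta invariants for Weyl fermion nets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $d$ be odd and let $V$ be a finite-dimensional unitary representation of a group $G$. We show that the local von Neumann algebras of the Weyl fermion in $d+1$ spacetime dimensions with multiplicity space $V$ form an invertible net. Repeated restriction to half-spaces attaches to this net a character of $\Omega^{\fr}_{d+2}(BG)$, a higher analogue of the Sutherland obstruction. We prove that on torsion classes, and so on all classes when $G$ is finite, this character is the exponentiated eta invariant. As a consequence, for compact $G$ the local algebras with their $G$-action determine the gauge anomaly $\ch_{(d+3)/2}(V)$, and in four dimensions also Witten's $\SU(2)$ anomaly. Either anomaly excludes an on-site lattice realization, an invariant invertible state and a symmetric boundary, even with infinite-dimensional sites and transformations that are not quasi-free. Without symmetry, the net of one Weyl fermion is isomorphic to a spin system exactly when $d\equiv3\pmod 8$.
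\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Bischoff and Karmakar \cite{BK} identified the level of a loop group net with an obstruction living on its local algebras: jump loops give a $G$-kernel, and its Sutherland class \cite{Su} is the level. This is the two-dimensional case of a broader expectation. For odd $d$, the anomaly of chiral fermions in $d+1$ spacetime dimensions should be the exponentiated eta invariant in dimension $d+2$ \cite{DF,FH,WY}. For $d=3$ this includes the triangle anomaly and Witten's $\SU(2)$ anomaly \cite{Wi}. The formula describes a partition function in a background gauge field. It does not say whether the anomaly can be read off from the local algebras and the global symmetry. Jump loops have no direct analogue for $d>1$, since nonconstant gauge transformations are then not implemented on Fock space.

A candidate invariant is available. Following the restriction method of Else and Nayak \cite{EN}, anomalies of lattice symmetries have been given homotopy-theoretic definitions in every dimension \cite{CGT,JY1,JY2,KX,Lu}. Jones, Sopenko and Thorngren \cite{JST} extended this to invertible nets of von Neumann algebras, and treated the Majorana and $E_8$ nets in $d=1$. To our knowledge, none of these invariants has been evaluated for a continuum theory with $d>1$. We evaluate it for Weyl fermions in all odd $d$.

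Write $\A_V$ for the Weyl net with multiplicity space $V$ (Section~\ref{ssec:Weyl}), and
\[
 \an_\A\colon\Omega^{\fr}_{d+2}(BG)\longrightarrow\TT
\]
for the anomaly of an invertible net $\A$ with an action of a discrete group $G$ (Definition~\ref{def:an}). The anomaly is invariant under all equivariant isomorphisms of bounded spread. Write $Z_V(M,f)$ for the exponentiated eta invariant \eqref{eq:Z} of a framed manifold $M$ with a map $f\colon M\to BG$.

\begin{thm}[Anomaly is the eta invariant]\label{thm:main}
For each odd $d\ge1$ there is a sign $\epsilon_d$ with the following property. For every group $G$ and every finite-dimensional unitary representation $V$, the net $\A_V$ is invertible, and
\[
 \an_{\A_V}[M,f]=Z_V(M,f)^{\epsilon_d}
\]
for every torsion class $[M,f]\in\Omega^{\fr}_{d+2}(BG)$. If $G$ is finite, this holds for every class.
\end{thm}

The sign depends only on conventions for orientation and chirality. For a compact Lie group, the finite subgroups suffice to recover the usual anomalies. For a representation of $\SU(2)$, let $\ell(V)$ be its Dynkin index, with $\ell(\CC^2)=1$.

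\begin{thm}[Compact Lie groups]\label{thm:compact}
Let $G$ be a compact Lie group, let $d$ be odd and put $k=(d+3)/2$. Let $\cN,\cN'$ be spin systems with on-site actions of $G$.
\begin{enumerate}
\item If $\A_V\otimes\cN$ and $\A_{V'}\otimes\cN'$ are equivariantly isomorphic, then $\ch_k(V)=\ch_k(V')$ in $H^{2k}(B^{\tp}G,\QQ)$. If $d=3$ and $G=\SU(2)$, then also $\ell(V)\equiv\ell(V')\pmod2$.
\item Suppose that $\ch_k(V)\ne0$, or that $d=3$, $G=\SU(2)$ and $\ell(V)$ is odd. Then $\A_V\otimes\cN$ is not equivariantly isomorphic to an on-site system, has no invariant invertible state, and has no symmetric boundary.
\end{enumerate}
\end{thm}

For connected $G$, the class $\ch_k(V)$ is the polynomial $X\mapsto\Tr_VX^k$ up to a constant. For $d=1$ and $G$ simple and simply connected, it is the level of the loop group representation on Fock space, in agreement with \cite{BK}. For $d=3$ it is the triangle anomaly.

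The sites in Theorem~\ref{thm:compact} may be infinite-dimensional, and isomorphisms need not be quasi-free or respect any Hamiltonian. Part (2) is therefore an interacting theorem of Nielsen--Ninomiya type; compare \cite{Li} for finite-dimensional sites. The absence of symmetric boundaries was predicted on physical grounds in \cite{JSY,TW}. If the on-site condition is dropped, every $V$ does have an exact lattice realization (Corollary~\ref{cor:lattice}); see \cite{TPF} for abelian models with $d=1,3$.

Theorem~\ref{thm:main} also has content for the trivial group.

\begin{thm}[One Weyl fermion]\label{thm:single}
If $d\equiv3\pmod8$, the net $\A_\CC$ is isomorphic to a spin system. For every other odd $d$, it does not become isomorphic to a spin system after tensoring with one.
\end{thm}

Jones, Sopenko and Thorngren conjecture that the net of a relativistic theory is invertible, and is isomorphic to a spin system precisely when its gravitational anomaly vanishes \cite[Section~1]{JST}. One Weyl fermion is free of local and global gravitational anomalies exactly for $d\equiv3\pmod8$ \cite{AW}. So their conjecture holds for this theory in every dimension.

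The proof of Theorem~\ref{thm:main} has three steps.

\smallskip
\noindent\textbf{(i) Lowering the dimension.} Restriction to half-spaces identifies $\pi_{d+2}$ of the $K$-theory of spin systems on $\ZZ^d$ with $\pi_2$ for a point, where the phase of a projective representation gives a number. For spin systems this is a version of \cite[Theorem~B]{JST}. We prove it by Wagoner's method \cite{Wa}, in a form that applies equally to free fermion systems and commutes with second quantization.

\smallskip
\noindent\textbf{(ii) Comparison with topological $K$-theory.} The free theory also maps to the $K$-theory of a quotient by the Roe algebra. Over a point, the Fock extension of the restricted unitary group shows that this second map computes the phase on torsion classes.

\smallskip
\noindent\textbf{(iii) The Weyl net.} A factorization theorem for entire functions gives an exact unitary of finite propagation that carries $\A_V$, together with its mirror image, onto a spin system. The symmetry then lies in the free theory, and its topological class is the coarse index of the Dirac operator. Bott periodicity and the mod $m$ index theorem finish the computation.

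\smallskip
The resulting formula is the one proposed by Freed and Hopkins for free fermions \cite{FH}, restricted to framed manifolds. The passage from a Fredholm module to a $\TT$-valued invariant of algebraic $K$-theory is in the spirit of Connes and Karoubi \cite{CK}. Framed manifolds do not detect the rational Pontryagin terms of the anomaly polynomial, and we do not recover those terms; see Remark~\ref{rmk:remaining}.

\subsection*{Organization}
Section~\ref{sec:notation} introduces nets, free systems and the eta invariant. Section~\ref{sec:anomaly} constructs the anomaly and establishes its formal properties. Section~\ref{sec:zero} contains the topological comparison and the zero-dimensional computation. The three theorems are proved in Section~\ref{sec:general}, and Section~\ref{sec:final} discusses their scope.

\section{Notation and preliminaries}\label{sec:notation}

Hilbert spaces are separable. Gradings are by $\ZZ/2$, and tensor products follow the Koszul sign rule. Groups are discrete unless a topology is mentioned; $B^{\tp}$ denotes the classifying space of a topological group. For $Y\subset\ZZ^d$, the set $Y^{+r}$ is its closed $r$-neighbourhood. A \emph{half-space} is a set $\{x_d\ge r\}$ (upper) or $\{x_d\le r\}$ (lower). The symbol $\pm$ stands for a sign that depends only on $d$ and on conventions.

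\subsection{Nets and spin systems}
The following setting is essentially that of \cite{JST}.

\begin{defi}
A \emph{net} on $\ZZ^d$ is a graded $*$-algebra $\A=\bigcup_F\A(F)$, with $F$ running over finite subsets of $\ZZ^d$. Each $\A(F)$ is a graded von Neumann algebra, the inclusions for $F\subset F'$ are unital and normal, and algebras of disjoint sets supercommute.

An \emph{isomorphism} of nets is a graded $*$-isomorphism $\phi$ for which there is an $r$, called a \emph{spread}, such that $\phi$ and $\phi^{-1}$ map the algebra of each $F$ normally into the algebra of $F^{+r}$. A \emph{$G$-net} is a net with a homomorphism $G\to\Aut(\A)$.
\end{defi}

Tensor products of nets are formed with the spatial tensor product for each $F$. A \emph{spin system} is a net $\cN(F)=\bigotimes_{x\in F}B(H_x)$ with nonzero graded Hilbert spaces $H_x$. An action on it is \emph{on-site} if it preserves each $\cN(\{x\})$. A net $\A$ is \emph{invertible} if $\A\otimes\A'$ is isomorphic to a spin system for some net $\A'$.

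An even, locally normal state $\omega$ of $\A$ is \emph{invertible} if such an isomorphism can be chosen to carry $\omega\otimes\omega'$, for some even locally normal state $\omega'$ of $\A'$, to a product of vector states of homogeneous vectors.

Two $G$-nets \emph{agree} on a half-space $Y$ if there are compatible graded isomorphisms $\psi\colon\A(F)\to\cB(F)$ for $F\subset Y$, and each $g\in G$ commutes with $\psi$ on operators localized far enough inside $Y$. A \emph{symmetric boundary} for $\A$ is an invertible $G$-net that agrees with $\A$ on an upper half-space and with the trivial net $\CC$ on a lower half-space.

\subsection{Free systems and second quantization}
For a projection $p$ on a Hilbert space $K$, let $\pi_p$ be the Fock representation of $\CAR(K)$ on $\Lambda(pK)\otimes\Lambda(\overline{p^\perp K})$.

\begin{lem}\label{lem:normal}
For $i=1,2$ let $v_i\colon K_0\to K_i$ be an isometry and $p_i$ a projection on $K_i$, and put $A_i=v_i^*p_iv_i$. The representations $\pi_{p_i}\circ\CAR(v_i)$ of $\CAR(K_0)$ are quasi-equivalent in each of the following cases:
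\begin{enumerate}
\item $A_1-A_2$ is of trace class;
\item $A_1$ is a projection and $p_2v_2-v_2A_1$ is Hilbert--Schmidt.
\end{enumerate}
\end{lem}
\begin{proof}
Field operators of vectors orthogonal to $v_iK_0$, multiplied by the parity operator, commute with the image of $\CAR(K_0)$. Together with that image they generate the Fock space from the vacuum. So the $i$th representation is quasi-equivalent to the GNS representation of the gauge-invariant quasi-free state with covariance $A_i$.

By \cite[Theorem~5.1]{PS}, two such states are quasi-equivalent if and only if $A_1^{1/2}-A_2^{1/2}$ and $(1-A_1)^{1/2}-(1-A_2)^{1/2}$ are Hilbert--Schmidt. In case (1) this follows from the inequality $\|A^{1/2}-B^{1/2}\|_2^2\le\|A-B\|_1$ \cite[Lemma~4.1]{PS}.

In case (2) write $p=A_1$ and $A=A_2$. The norms
\[
 \|A^{1/2}p^\perp\|_2=\|p_2v_2p^\perp\|_2,\qquad
 \|(1-A)^{1/2}p\|_2=\|p_2^\perp v_2p\|_2
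\]
are finite. Since $0\le1-\sqrt t\le\sqrt{1-t}$ on $[0,1]$, the operator $A^{1/2}-p=A^{1/2}p^\perp-(1-A^{1/2})p$ is Hilbert--Schmidt. The second condition is symmetric.
\end{proof}

A \emph{free system} is a family of Hilbert spaces $K_x=K_x^+\oplus K_x^-$, $x\in\ZZ^d$. An \emph{isomorphism} of free systems is a unitary $u\colon\bigoplus K_x\to\bigoplus K'_x$ such that $u_{xy}=0$ for $|x-y|$ larger than some $r$, and all blocks $u_{xy}^{+-}$, $u_{xy}^{-+}$ are Hilbert--Schmidt. Free systems form a symmetric monoidal groupoid $\cS^{\free}$ under direct sum. Spin systems form one, $\cS^{\inter}$, under tensor product.

Taking $H_x=\Lambda(K_x^+)\otimes\Lambda(\overline{K_x^-})$ turns a free system into a spin system. By Lemma~\ref{lem:normal}(2), $\CAR(u)$ extends to an isomorphism of spin systems. We obtain a symmetric monoidal functor
\[
 \Lambda\colon\cS^{\free}\longrightarrow\cS^{\inter}.
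\]
The \emph{standard} free system $K$ has $K_x^\pm=\ell^2$, and the standard spin system is $\cM=\Lambda K$.

\subsection{Weyl nets}\label{ssec:Weyl}
Let $d$ be odd and let $S$ be an irreducible complex module for self-adjoint Clifford generators $\gamma_1,\dots,\gamma_d$. Put
\[
 L=L^2(\RR^d,S),\qquad D=-i\sum_j\gamma_j\partial_j,\qquad P=1_{(0,\infty)}(D).
\]
For finite $F\subset\ZZ^d$ let $L_F\subset L$ consist of the functions supported in $F+[0,1)^d$. The \emph{Weyl net} is
\[
 \A_V(F)=\pi_{P\otimes1}\big(\CAR(L_F\otimes V)\big)''.
\]
These are the time-zero field algebras of the Weyl fermion in its vacuum representation. The action of $G$ on $V$ makes $\A_V$ a $G$-net. Replacing $P$ by $P^\perp$ gives the net $\A_V'$ of opposite chirality, on which we let $G$ act trivially.

\subsection{Framed bordism and the eta invariant}
We identify $\Omega_k^{\fr}(X)$ with the stable homotopy group $\pi_k^s(X_+)$. Let $M$ be a closed stably framed Riemannian manifold of dimension $d+2$. A map $f\colon M\to BG$ defines a flat bundle $V_f$. Let $\xi(M,V_f)=\frac12(\eta+\dim\ker)$ be the reduced eta invariant of the Dirac operator twisted by $V_f$. Let $\mathrm{cs}$ be the Chern--Simons form of $\hat A$ from the flat connection of the framing to the Levi-Civita connection. Define
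\begin{equation}\label{eq:Z}
 Z_V(M,f)=\exp2\pi i\Big(\xi(M,V_f)-\dim V\int_M\mathrm{cs}\Big).
\end{equation}
By the index theorem of \cite{APS}, this is a character of $\Omega^{\fr}_{d+2}(BG)$. For $d\equiv3\pmod4$ the integral vanishes for degree reasons.

For a pointed space $X$ put $\pi_k(X;\ZZ/m)=[S^{k-1}\cup_me^k,X]$. Restriction to $S^{k-1}$ is a map $\partial$ onto the elements of $\pi_{k-1}(X)$ killed by $m$. If $\pi_{k-1}(X)=0$, then $\pi_k(X;\ZZ/m)=\pi_k(X)/m$. The same notation is used for spectra. The representation $V$ gives a map of spectra $\Sigma^\infty BG_+\to ku$. As $d+3$ is even, this induces
\[
 \ind_V\colon\Omega^{\fr}_{d+3}(BG;\ZZ/m)\longrightarrow\pi_{d+3}(ku;\ZZ/m)=\ZZ/m .
\]

A class $y$ on the left is represented by a framed manifold over $BG$ whose boundary consists of $m$ copies of some $(M,f)$, and $\partial y=[M,f]$. The index of the twisted Dirac operator with Atiyah--Patodi--Singer boundary conditions is $m\big(\dim V\int_M\mathrm{cs}-\xi(M,V_f)\big)$. The theorem of Freed and Melrose \cite{FM} says that modulo $m$ this index equals the topological index $\ind_V(y)$. Hence
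\begin{equation}\label{eq:FM}
 Z_V(\partial y)=\exp\big(\pm2\pi i\ind_V(y)/m\big).
\end{equation}

We use a functorial plus construction, taken with respect to the maximal perfect subgroup. Put $W_n=G\wr S_n$ and $W=\bigcup_nW_n$. The Barratt--Priddy--Quillen--Segal theorem \cite{Se} identifies $BW^+$ with the base component of $\Omega^\infty\Sigma^\infty BG_+$. Thus
\begin{equation}\label{eq:BPQ}
 \pi_k(BW^+)=\Omega_k^{\fr}(BG)\qquad(k\ge1).
\end{equation}
The representations of $W_n$ on $V^{\oplus n}$ give a homomorphism $\mu_V\colon W\to U_\infty=\bigcup_nU(n)$. They are compatible with the symmetric monoidal structures. So the map $BW^+\to B^{\tp}U_\infty$ induced by $\mu_V$ is the infinite loop extension of $V$, and it induces $\ind_V$ on $\pi_{d+3}(-;\ZZ/m)$.

\section{Anomalies from restriction to half-spaces}\label{sec:anomaly}

\subsection{Stable automorphism groups}
In this subsection and the next, $\cS$ is either $\cS^{\inter}$ or $\cS^{\free}$. We write $\otimes$ for its product and $M$ for its standard object. For $Y\subset\ZZ^d$, let $\cS(Y)$ be the full subgroupoid of systems that are trivial outside $Y$, and let $M_Y$ be the part of $M$ on $Y$.

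An automorphism is \emph{supported in $Y$} if it is the identity on every site outside $Y$. It is then an automorphism of the part on $Y$, tensored with the identity. For spin systems this holds because the supercommutant of $1\otimes B(H')$ in $B(H)\otimes B(H')$ is $B(H)\otimes1$. In particular, automorphisms with disjoint supports commute. Put
\[
 \Gamma(Y)=\varinjlim_n\Aut(M_Y^{\otimes n}),\qquad \KK(Y)=B\Gamma(Y)^+,
\]
where the limit is along $\alpha\mapsto\alpha\otimes1$.

Every object $A$ of $\cS(Y)$ satisfies $A\otimes M_Y\cong M_Y$. By the group completion theorem \cite[Theorem~IV.4.10]{We}, the commutator subgroup of $\Gamma(Y)$ is perfect, and $\KK(Y)$ is the group completion of $B\cS(Y)$. In particular $\KK(Y)$ is a connected infinite loop space. An action of a group $H$ on an object of $\cS(Y)$ therefore has a \emph{class} in $[BH,\KK(Y)]$. Isomorphic actions have the same class, classes add under $\otimes$, and a trivial action has class zero.

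\subsection{Lowering the dimension}
Let $d\ge1$ and $\Gamma=\Gamma(\ZZ^d)$. Define
\[
 \Gamma_+=\bigcup_r\Gamma(\{x_d\ge-r\}),\qquad
 \Gamma_-=\bigcup_r\Gamma(\{x_d\le r\}),\qquad
 \Gamma_0=\bigcup_r\Gamma(\{|x_d|\le r\}).
\]
These subgroups are normal because spreads are finite, and $\Gamma_0=\Gamma_+\cap\Gamma_-$.

\begin{lem}\label{lem:swindle}
For a half-space $Y$, the space $\KK(Y)$ is contractible. Hence $\Gamma_+$ and $\Gamma_-$ are acyclic. The map $\KK(\ZZ^{d-1})\to B\Gamma_0^+$ is an equivalence.
\end{lem}
\begin{proof}
Let $T$ be the unit translation into $Y$. The formula $\Sigma A=\bigotimes_{j\ge0}T^jA$ involves finitely many nontrivial factors at each site, and $\Sigma$ does not increase spreads. So $\Sigma$ is a symmetric monoidal endofunctor of $\cS(Y)$. Translation is an isomorphism of spread one, and therefore $\Sigma=\id\otimes T\Sigma\cong\id\otimes\Sigma$. It follows that the identity of $\KK(Y)$ is null-homotopic.

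A system on the slab $\{|x_d|\le r\}$ is isomorphic to a system on $\ZZ^{d-1}\times\{0\}$, by merging the sites of each column. So the inclusion of $\cS(\ZZ^{d-1})$ into the groupoid of each slab is an equivalence. Now pass to the limit in $r$.
\end{proof}

The commutative square
\begin{equation}\label{eq:square}
\begin{array}{ccc}
 B\Gamma_0^+&\longrightarrow&B\Gamma_+^+\\
 \downarrow&&\downarrow\\
 B\Gamma_-^+&\longrightarrow&\KK(\ZZ^d)
\end{array}
\end{equation}
has two contractible corners. It therefore defines a map
\[
 \sigma\colon\KK(\ZZ^{d-1})\longrightarrow\Omega\KK(\ZZ^d).
\]
Second quantization preserves supports. So it gives a map of squares, and $\Lambda$ commutes with $\sigma$ up to homotopy.

\begin{prop}\label{prop:deloop}
For both groupoids and all $k\ge1$, the map $\sigma\colon\pi_k\KK(\ZZ^{d-1})\to\pi_{k+1}\KK(\ZZ^d)$ is an isomorphism.
\end{prop}
\begin{proof}
We begin with the swap construction of \cite{ANW}. Let $\alpha\in\Aut(M^{\otimes n})$ have spread $s$. Let $S_Y$ exchange the two factors of $M^{\otimes n}\otimes M^{\otimes n}$ at the sites of $Y$, and put
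\[
 \tau_Y(\alpha)=(\alpha\otimes1)\,S_Y\,(\alpha^{-1}\otimes1)\,S_Y .
\]
This automorphism is supported in $Y^{+s}$. It agrees with $\alpha\otimes\alpha^{-1}$ on every site $x$ with $\{x\}^{+s}\subset Y$. There are two consequences.

First, taking for $Y$ an upper half-space gives $\alpha\otimes\alpha^{-1}\in\Gamma_+\Gamma_-$. For $\beta\in\Aut(M^{\otimes n})$ we have $[\alpha,\beta]\otimes1=[\alpha\otimes\alpha^{-1},\beta\otimes1]$, so $\Gamma_+\Gamma_-$ contains all commutators. Since $\Gamma_\pm$ are perfect,
\[
 E:=[\Gamma,\Gamma]=\Gamma_+\Gamma_- .
\]

Second, let $Y_0$ be a slab and $Y=Y_0^{+s}$. Then $\tau_Y(\alpha)^{-1}(\alpha\otimes\alpha^{-1})$ is supported outside $Y_0$. On the subgroup $\Aut(M_{Y_0}^{\otimes n})$, conjugation by $\alpha$ therefore equals conjugation by $\tau_Y(\alpha)\in\Gamma_0$. Every homology class of $\Gamma_0$ comes from such a subgroup. Hence $\Gamma$ acts trivially on $H_*(\Gamma_0)$.

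The space $BE^+$ is the universal cover of $\KK(\ZZ^d)$, and we may put it in the last corner of \eqref{eq:square}. Let
\[
 \bar\Gamma=E/\Gamma_-=\Gamma_+/\Gamma_0 .
\]
Since $\Gamma_-$ is acyclic, $BE^+\to B\bar\Gamma^+$ is an equivalence. This identifies $\sigma$ with the canonical map from $B\Gamma_0^+$ to the homotopy fibre $\Phi\simeq\Omega B\bar\Gamma^+$ of $B\Gamma_+^+\to B\bar\Gamma^+$.

Compare the fibrations
\[
 B\Gamma_0\to B\Gamma_+\to B\bar\Gamma,\qquad
 \Phi\to B\Gamma_+^+\to B\bar\Gamma^+ .
\]
The maps of total spaces and of bases are homology isomorphisms. In both fibrations the fundamental group of the base acts trivially on the homology of the fibre. By Zeeman's comparison theorem \cite{Ze}, $B\Gamma_0\to\Phi$ is a homology isomorphism. Both $B\Gamma_0^+$ and $\Phi$ are connected $H$-spaces, so $B\Gamma_0^+\to\Phi$ is an equivalence.
\end{proof}

\subsection{The anomaly of an invertible net}
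Over a point, a graded automorphism of $B(H)$ is implemented by a homogeneous unitary. The parity of the implementer is a homomorphism $\Gamma^{\inter}(\pt)\to\ZZ/2$. So the commutator subgroup $E^{\inter}$ of $\Gamma^{\inter}(\pt)$ is implemented by even unitaries. These form a central extension of $E^{\inter}$ by $\TT$, whose class defines
\[
 \lambda\colon\pi_2\KK^{\inter}(\pt)=H_2(E^{\inter},\ZZ)\longrightarrow\TT .
\]

Let $\A$ be an invertible $G$-net. Choose an isomorphism $\A\otimes\A'\cong\cM^{\otimes l}$. The group $W_n$ acts on $(\A\otimes\A')^{\otimes n}\cong\cM^{\otimes ln}$, by acting on and permuting the copies of $\A$ while fixing the copies of $\A'$. These actions define a homomorphism
\[
 \rho_\A\colon W\longrightarrow\Gamma^{\inter}(\ZZ^d).
\]

\begin{defi}\label{def:an}
The \emph{anomaly} $\an_\A$ is the following composite, in which the first group is $\Omega^{\fr}_{d+2}(BG)$ by \eqref{eq:BPQ}:
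\[
 \pi_{d+2}(BW^+)\xrightarrow{\ \rho_{\A}\ }\pi_{d+2}\KK^{\inter}(\ZZ^d)
 \xrightarrow{\ \sigma^{-d}\ }\pi_2\KK^{\inter}(\pt)\xrightarrow{\ \lambda\ }\TT .
\]
\end{defi}

This is a numerical form of the anomaly index of \cite[Definition~6.8]{JST}. It commutes with restriction to subgroups of $G$.

\begin{prop}\label{prop:properties}
Let $d\ge1$, and let $\A,\cB$ be invertible $G$-nets.
\begin{enumerate}
\item The anomaly depends only on the equivariant isomorphism class, and $\an_{\A\otimes\cB}=\an_\A\an_\cB$.
\item If $\A$ is a spin system with on-site action, then $\an_\A=1$.
\item If $\A$ has a $G$-invariant invertible state, then $\an_\A=1$.
\item If $\A$ and $\cB$ agree on a half-space, then $\an_\A=\an_\cB$. In particular, if $\A$ has a symmetric boundary, then $\an_\A=1$.
\end{enumerate}
\end{prop}
\begin{proof}
The commutator subgroup of $W_n$ is perfect for $n\ge5$, so $BW^+$ is the homotopy colimit of the $BW_n^+$. A map from $BW_n^+$ to an $H$-space is determined up to homotopy by its restriction to $BW_n$. It therefore suffices to compare the classes of the $W_n$-actions for each fixed $n$.

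(1) Let $\A'$ and $\A''$ be two complements, with resulting actions $\rho'$ and $\rho''$. On $(\A\otimes\A')^{\otimes n}\otimes(\A\otimes\A'')^{\otimes n}$, exchanging the two copies of $\A^{\otimes n}$ conjugates $\rho'\otimes1$ to $1\otimes\rho''$. So the class is independent of the choices, and it is then invariant under equivariant isomorphism. With the complement $\A'\otimes\cB'$, the action for $\A\otimes\cB$ is isomorphic to $\rho_\A\otimes\rho_\cB$.

(2) The action of $W_n$ on $\A^{\otimes n}$ is on-site. It is thus the tensor product of an action on an upper half-space and an action on a lower half-space. Both have class zero by Lemma~\ref{lem:swindle}.

(3) Choose the complement provided by the invertible state. The resulting action $\rho$ of $W_n$ on a spin system preserves a product state $\bigotimes_x\Omega_x$. After reversing the grading of some $H_x$, all $\Omega_x$ are even. Let $H_x^\infty$ be the infinite tensor power of $H_x$ along $\Omega_x$.

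Suppose $\alpha$ has spread $r$ and preserves the state. Then $\alpha\colon B(H_F)\to B(H_{F^{+r}})$ has the form $a\mapsto a\otimes1$ for a graded factorization $H_{F^{+r}}\cong H_F\otimes H'$. Since the state on $B(H_F)$ is pure, $\Omega_{F^{+r}}$ corresponds to $\Omega_F\otimes\Omega'$ for an even unit vector $\Omega'$. Taking infinite tensor powers of this factorization shows that $\alpha^{\otimes\infty}$ extends normally to $B(H_F^\infty)$. We obtain an action $\rho^\infty$ on the spin system $(H_x^\infty)$, with $\rho\otimes\rho^\infty\cong\rho^\infty$. Hence $\rho$ has class zero.

(4) By symmetry we may take an upper half-space. Identify $(\A\otimes\A'\otimes\cB\otimes\cB')^{\otimes n}$ with a tensor power $\cN$ of $\cM$. It carries the two actions $\rho_\A$ and $\rho_\cB$ of $W_n$. Exchanging $\A$ and $\cB$ through $\psi$ gives a graded, locally normal homomorphism $\gamma$ of bounded spread, defined on the operators of $\cN$ localized in some upper half-space $Y$. On operators far enough inside $Y$ we have $\gamma^2=\id$ and $\gamma\rho_\A(w)=\rho_\cB(w)\gamma$.

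Let $s_x\in(\cN\otimes\cN)(\{x\})$ be the even unitary exchanging the two factors at $x$. For $x\in Y$, the elements $t_x=(\gamma\otimes1)(s_x)$ are commuting even unitaries, each localized uniformly near $x$. Hence
\[
 \kappa=\prod_{x\in Y}\Ad t_x\ \circ\ \prod_{x\in Y}\Ad s_x
\]
is an automorphism of $\cN\otimes\cN$ of bounded spread. Far inside $Y$ it equals $(\gamma\otimes1)S_Y(\gamma\otimes1)S_Y=\gamma\otimes\gamma$. So $\kappa$ conjugates $\rho_\A\otimes1$ to $\rho_\cB\otimes1$ modulo $\Gamma_-$. Since $\Gamma_-$ is acyclic, $B\Gamma^+\to B(\Gamma/\Gamma_-)^+$ is an equivalence, and the two classes coincide.
\end{proof}

\section{The topological comparison and the zero-dimensional case}\label{sec:zero}

\subsection{The quotient by the Roe algebra}
For $Y\subset\ZZ^d$, let $\mathfrak B(Y)$ be the norm closure of the bounded operators of finite propagation on $\bigoplus_{x\in Y}\ell^2$. The \emph{Roe algebra} $\mathfrak C(Y)$ is the closed ideal generated by those with compact matrix entries. Put
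\[
 \fQ(Y)=\mathfrak B(Y)/\mathfrak C(Y),\qquad
 \KK^{\tp}(Y)=B^{\tp}U_\infty(\fQ(Y)),
\]
with the norm topology on unitary groups. Then $\pi_k\KK^{\tp}(Y)=K_k(\fQ(Y))$ for $k\ge1$. Infinite repetition at each site shows that $K_*(\mathfrak B(Y))=0$. So the boundary map
\begin{equation}\label{eq:boundary}
 K_k(\fQ(Y))\longrightarrow K_{k-1}(\mathfrak C(Y))
\end{equation}
is an isomorphism.

We use two standard facts from coarse index theory \cite[Chapters~6, 11 and 12]{HR}.
\begin{enumerate}
\item[(R1)] The Roe algebra of a half-space has zero $K$-theory.
\item[(R2)] Let $d$ be odd and identify $L_{\{x\}}$ with $\ell^2$. Then $K_0(\mathfrak C(\ZZ^d))=0$ and $K_1(\mathfrak C(\ZZ^d))\cong\ZZ$. The latter group is generated by the coarse index $[\exp(2\pi i\,h(D))]$ of the Dirac operator, where $h$ is continuous and increasing from $0$ to $1$, with $2h-1$ odd.
\end{enumerate}

Define closed ideals $\fQ_+,\fQ_-,\fQ_0$ of $\fQ=\fQ(\ZZ^d)$ from upper half-spaces, lower half-spaces and slabs, as we did for $\Gamma$. Then $\fQ_++\fQ_-=\fQ$ and $\fQ_+\cap\fQ_-=\fQ_+\fQ_-=\fQ_0$. By (R1) and \eqref{eq:boundary}, $K_*(\fQ_\pm)=0$. The algebra of a slab is a matrix algebra over $\fQ(\ZZ^{d-1})$, so $\fQ(\ZZ^{d-1})\to\fQ_0$ is an isomorphism on $K$-theory.

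The spaces $B^{\tp}U_\infty$ of these ideals form a square like \eqref{eq:square}, which gives
\[
 \sigma\colon\KK^{\tp}(\ZZ^{d-1})\longrightarrow\Omega\KK^{\tp}(\ZZ^d).
\]
This map is an isomorphism on $\pi_k$ for $k\ge1$. Indeed, $\fQ_+/\fQ_0=\fQ/\fQ_-$, and $\sigma$ is up to sign the inverse of the Mayer--Vietoris boundary map.

For an automorphism $u$ of a sum of standard free systems, the blocks $u^{+-}$ and $u^{-+}$ lie in matrices over the Roe algebra. Hence $u\mapsto u^{++}$ is a homomorphism $\Gamma^{\free}(Y)\to U_\infty(\fQ(Y))$, compatible with inclusions of subsets. The spaces $B^{\tp}U_\infty$ have abelian fundamental groups, so they are unchanged by the plus construction. We obtain maps
\begin{equation}\label{eq:zigzag}
 \KK^{\inter}(\ZZ^d)\xleftarrow{\ \Lambda\ }\KK^{\free}(\ZZ^d)\xrightarrow{\ t\ }\KK^{\tp}(\ZZ^d),
\end{equation}
both of which commute with $\sigma$.

\subsection{The Fock extension}
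The algebra $\fQ(\pt)$ is the Calkin algebra. So $\pi_2\KK^{\tp}(\pt)=0$, $\pi_3\KK^{\tp}(\pt)=\ZZ$, and $\pi_3(\KK^{\tp}(\pt);\ZZ/m)=\ZZ/m$.

\begin{prop}\label{prop:point}
For every $m$ and every $y\in\pi_3(\KK^{\free}(\pt);\ZZ/m)$,
\[
 \lambda(\Lambda_*\partial y)=\exp\big(\pm2\pi i\,t_*(y)/m\big).
\]
\end{prop}
\begin{proof}
The automorphism group of $K^{\oplus n}$ over a point is the restricted unitary group $U_{\mathrm{res}}$. We need two facts about it, in its Banach Lie group topology \cite[Sections~6.2, 6.6 and Chapter~10]{PrS}. The map $u\mapsto u^{++}$ is a homotopy equivalence onto the unitary group of the Calkin algebra. Over the identity component $U^0_{\mathrm{res}}$, the implementers on Fock space are even and form a central extension by $\TT$; this is a principal bundle whose boundary map $\pi_2(U^0_{\mathrm{res}})\to\pi_1(\TT)$ is an isomorphism.

These statements are compatible with increasing $n$. Let $U^0$ be the resulting stable group. The extension is classified by a class $c\in H^3(B^{\tp}U^0,\ZZ)$. By the two facts, evaluation of $c$ agrees up to sign with the isomorphism
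\[
 t_*\colon\pi_3(B^{\tp}U^0)\longrightarrow\pi_3\KK^{\tp}(\pt)=\ZZ .
\]

The commutator subgroup $E^{\free}$ of $\Gamma^{\free}(\pt)$ lies in $U^0$. The restriction of the extension to this discrete group is the pullback under $\Lambda$ of the extension defining $\lambda$. Let $\nu\in H^2((BE^{\free})^+,\TT)$ be its class. The pullback of $c$ to $(BE^{\free})^+$ is the Bockstein of $\nu$ for the sequence $\ZZ\to\RR\to\TT$.

Now lift $y$ to a map from the Moore space $X=S^2\cup_me^3$ into the universal cover $(BE^{\free})^+$. The class $y^*\nu\in H^2(X,\TT)=\{z:z^m=1\}$ is $\lambda(\Lambda_*\partial y)$. Its Bockstein in $H^3(X,\ZZ)=\ZZ/m$ is $y^*c=\pm t_*(y)$. This Bockstein sends $e^{2\pi ij/m}$ to $\pm j$, which proves the formula.
\end{proof}

\section{Weyl nets in every odd dimension}\label{sec:general}

Throughout this section $d$ is odd.

\subsection{A unitary of finite propagation}
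Choose a real even function $\varphi$ with $\hat\varphi\in C_c^\infty(\RR)$ and $\|\varphi\|_2=1$, and put
\[
 h(s)=\int_{-\infty}^s\varphi(s')^2\,ds' .
\]
Then $h$ is entire of exponential type, $0\le h\le1$ on $\RR$, and $h(-s)=1-h(s)$. The difference $h-1_{(0,\infty)}$ decreases rapidly at infinity.

Akhiezer's theorem \cite[Theorem~7.5.1]{Bo} says that an entire function of exponential type which is bounded and nonnegative on $\RR$ equals $|a|^2$ there, for some entire $a$ of exponential type. Apply it to $h$ and put $b(s)=a(-s)$. On $\RR$ we have $|a|^2=h$ and $|b|^2=1-h$. Hence
\[
 U=\begin{pmatrix}a(D)&b(D)\\-b(D)^*&a(D)^*\end{pmatrix}
\]
is a unitary on $L\oplus L$. By the Paley--Wiener--Schwartz theorem, $\hat a$ and $\hat b$ are compactly supported distributions. Since $e^{isD}$ has propagation at most $|s|$, the unitary $U$ has finite propagation.

Regard $L\oplus L$ as the standard free system $K$, with $K^+=L\oplus0$. Let $p=1\oplus0$ be the projection onto $K^+$.

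\begin{prop}\label{prop:invertible}
The map $\CAR(U\otimes1)$ extends to an isomorphism of nets
\[
 \A_V\otimes\A_V'\cong\cM^{\otimes\dim V}.
\]
In particular, $\A_V$ is invertible.
\end{prop}
\begin{proof}
The two nets are generated by $\CAR((L\oplus L)\otimes V)$ in the Fock representations of $(P\oplus P^\perp)\otimes1$ and $p\otimes1$ respectively. We have
\begin{equation}\label{eq:difference}
 U^*pU-(P\oplus P^\perp)=
 \begin{pmatrix}h-1_{(0,\infty)}&\bar ab\\ a\bar b&1_{(0,\infty)}-h\end{pmatrix}(D).
\end{equation}
All entries are bounded and rapidly decreasing, since $|ab|=\sqrt{h(1-h)}$. The same is then true of $p-U(P\oplus P^\perp)U^*$.

Let $g$ be a bounded rapidly decreasing function, and let $\chi$ be the characteristic function of a bounded set. The operator $|g|^{1/2}(D)\chi$ has a square integrable kernel. Hence $\chi g(D)\chi$ is of trace class.

Apply Lemma~\ref{lem:normal}(1) to $K_0=(L_F\oplus L_F)\otimes V$, with one isometry the inclusion and the other the restriction of $U\otimes1$. It shows that $\CAR(U\otimes1)$ extends to a normal map from $(\A_V\otimes\A_V')(F)$ into $\cM^{\otimes\dim V}(F^{+r})$, with $r$ independent of $F$. The same argument applies to $U^*\otimes1$. By normality the extensions are compatible and mutually inverse.
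\end{proof}

\subsection{The anomaly}
Consider the projection of finite propagation
\[
 e=U(1\oplus0)U^*=\begin{pmatrix}h&-ab\\-\bar a\bar b&1-h\end{pmatrix}(D).
\]
Its off-diagonal corners are rapidly decreasing functions of $D$, so their matrix entries are Hilbert--Schmidt. Therefore
\[
 \theta(g)=1+e\otimes(g-1),\qquad g\in U(n),
\]
is an automorphism of the free system $K\otimes\CC^n$. This defines a homomorphism $\theta\colon U_\infty\to\Gamma^{\free}(\ZZ^d)$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Use the complement and the isomorphism of Proposition~\ref{prop:invertible}. An element $w\in W_n$ acts on $(\A_V\otimes\A_V')^{\otimes n}$ as the Bogoliubov automorphism of $(1\otimes\mu_V(w))\oplus1$. Conjugating this unitary by $U\otimes1$ gives $\theta(\mu_V(w))$. Thus
\begin{equation}\label{eq:factor}
 \rho_{\A_V}=\Lambda\circ\theta\circ\mu_V .
\end{equation}

Let $\bar h\in\fQ(\ZZ^d)$ be the class of $e^{++}=h(D)$. It is a projection, and $t\theta(g)=1+\bar h\otimes(g-1)$. So $t\theta$ is induced by the $*$-homomorphism $\CC\to\fQ(\ZZ^d)$ sending $1$ to $\bar h$. The boundary map \eqref{eq:boundary} sends $[\bar h]$ to the coarse index of $D$. By (R2), this $*$-homomorphism is an isomorphism on $K_0$ and $K_1$. By Bott periodicity, the induced map
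\begin{equation}\label{eq:Bott}
 \bar h_*\colon B^{\tp}U_\infty\longrightarrow\KK^{\tp}(\ZZ^d)
\end{equation}
is a weak equivalence.

A torsion class in $\Omega^{\fr}_{d+2}(BG)$ has the form $\partial y$ for some $m$ and some $y\in\pi_{d+3}(BW^+;\ZZ/m)$. By Proposition~\ref{prop:deloop} for free systems and the five lemma, there is a class $y_0\in\pi_3(\KK^{\free}(\pt);\ZZ/m)$ with
\[
 (\theta\mu_V)_*y=\sigma^dy_0 .
\]
We follow this identity through the two maps of \eqref{eq:zigzag}.

Applying $\Lambda$ and $\partial$, and using \eqref{eq:factor}, we get
\[
 \an_{\A_V}(\partial y)=\lambda(\Lambda_*\partial y_0).
\]
Applying $t$, we get $\sigma^dt_*(y_0)=\bar h_*(\ind_V(y))$. On integral homotopy groups, both $\sigma^d$ and \eqref{eq:Bott} are isomorphisms of infinite cyclic groups, and they do not depend on $G$, $V$ or $m$. Hence $t_*(y_0)=\pm\ind_V(y)$. Proposition~\ref{prop:point} now gives
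\begin{equation}\label{eq:index}
 \an_{\A_V}(\partial y)=\exp\big(\pm2\pi i\ind_V(y)/m\big).
\end{equation}
Comparison with \eqref{eq:FM} proves the formula. For finite $G$, the group $\pi^s_{d+2}(BG_+)$ is finite.
\end{proof}

\begin{cor}[Exact lattice symmetry]\label{cor:lattice}
For every $G$ and $V$ there is an action of $G$ on a spin system on $\ZZ^d$, of uniformly bounded spread, whose anomaly on torsion classes is $(Z_V/Z_\CC^{\dim V})^{\epsilon_d}$. Up to the sign $\epsilon_d$, this is the exponentiated rho invariant of $V$.
\end{cor}
\begin{proof}
Take the action on $\A_V\otimes\A_V'\cong\cM^{\otimes\dim V}$. For the trivial action on $V$, this is an on-site system. By Proposition~\ref{prop:properties}(1) and (2), the anomaly of $\A_V'$ is therefore inverse to that of $\A_\CC^{\otimes\dim V}$. Now apply Theorem~\ref{thm:main}.
\end{proof}

\subsection{Compact Lie groups}
For a representation $V$ of a compact Lie group, the map $\ind_V$ is defined on $\Omega^{\fr}_{d+3}(B^{\tp}G;\ZZ/m)$ as before. It is compatible with restriction to subgroups. The next lemma is standard, compare \cite{Fe}; we recall the proof.

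\begin{lem}\label{lem:finite}
Every class in $\Omega^{\fr}_*(B^{\tp}G;\ZZ/m)$ comes from a finite subgroup of $G$.
\end{lem}
\begin{proof}
Let $N$ be the normalizer of a maximal torus $T$. Then $\chi(G/N)=1$. So the transfer \cite{BG}, followed by the projection, is a self-map of $\Sigma^\infty B^{\tp}G_+$ that induces the identity on homology. It is thus an equivalence, and every class comes from $B^{\tp}N$.

Let $T_\infty$ be the torsion subgroup of $T$. Since $T/T_\infty$ is a rational vector space, $H^2(N/T,T_\infty)\to H^2(N/T,T)$ is onto. Hence $N$ contains an extension $N_\infty$ of $N/T$ by $T_\infty$. The map $BT_\infty\to B^{\tp}T$ is an isomorphism on homology mod $m$. The same then holds for $BN_\infty\to B^{\tp}N$, and so also for stable homotopy mod $m$. Finally, $N_\infty$ is a union of finite subgroups.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:compact}]
Suppose that $\A_V$ and $\A_{V'}$ have the same anomaly on every finite subgroup of $G$. By \eqref{eq:index} and Lemma~\ref{lem:finite},
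\begin{equation}\label{eq:same}
 \ind_V=\ind_{V'}\quad\text{on }\Omega^{\fr}_{2k}(B^{\tp}G;\ZZ/m)\text{ for every }m .
\end{equation}
The map given by $V$ sends an integral class $z\in\Omega_{2k}^{\fr}(B^{\tp}G)$ to $\langle\ch_k(V),z\rangle\in\pi_{2k}(ku)=\ZZ$. By \eqref{eq:same}, the integer $\langle\ch_k(V)-\ch_k(V'),z\rangle$ is divisible by every $m$, so it is zero. Framed bordism classes span rational homology. Hence $\ch_k(V)=\ch_k(V')$.

Now let $d=3$ and $G=\SU(2)$, and let $\beta\in\pi_2(ku)$ be the Bott class. On the bottom cell $S^4\to B^{\tp}\SU(2)$, the reduced class of $V$ is $\pm\ell(V)\beta^2$. Choose $\tilde\eta\in\pi_2^s(S^0;\ZZ/2)$ such that $\partial\tilde\eta$ is the Hopf class $\eta$. The complex $e$-invariant of $\eta$ is $\frac12$ \cite{Ad}, which means that $\tilde\eta$ maps to $\beta$ mod $2$. Composing $\tilde\eta$ with the bottom cell gives a class in $\Omega_6^{\fr}(B^{\tp}\SU(2);\ZZ/2)$ on which $\ind_V$ equals $\ell(V)$ mod $2$. So \eqref{eq:same} gives $\ell(V)\equiv\ell(V')\pmod2$.

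Under the hypothesis of (1), the anomalies agree by Proposition~\ref{prop:properties}(1) and (2). This proves (1). Under the hypothesis of (2), the argument above with $V'=0$ shows that the anomaly of $\A_V$ is nontrivial on some finite subgroup. The net $\A_V\otimes\cN$ has the same anomaly. The three conclusions follow from Proposition~\ref{prop:properties}(2), (3) and (4).
\end{proof}

\subsection{One Weyl fermion}
\begin{proof}[Proof of Theorem~\ref{thm:single}]
Let $G$ be trivial and $V=\CC$. Then $\ind_\CC$ is induced by the unit map of $ku$. So \eqref{eq:index} says that
\[
 \an_{\A_\CC}=\exp(\pm2\pi i\,e_\CC)\quad\text{on }\pi^s_{d+2},
\]
where $e_\CC$ is the complex $e$-invariant. Adams \cite{Ad} proved that $e_\CC$ is nonzero on $\pi^s_{4j-1}$ and on $\pi^s_{8j+1}$ for all $j\ge1$. This covers $d\equiv1\pmod4$ and $d\equiv7\pmod8$. Spin systems have trivial anomaly, so the second assertion follows from Proposition~\ref{prop:properties}(1).

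Let $d\equiv3\pmod8$. The module $S$ is then quaternionic: there is an antiunitary $C$ with $C^2=-1$ that commutes with each $i\gamma_j$. Acting pointwise on $L$, it commutes with $D$. Hence $Cg(D)C^{-1}=\bar g(D)$ for bounded functions $g$. On $L\oplus L$ consider the conjugation
\[
 J=\begin{pmatrix}0&-C\\C&0\end{pmatrix}.
\]
Let $\mathsf a(f)$ denote the annihilation operators. The fields $\mathsf a(f_1)^*+\mathsf a(C^{-1}f_2)$ identify the self-dual CAR algebra of $(L\oplus L,J)$ with $\CAR(L)$, preserving localization. The Weyl vacuum has basis projection $P\oplus P^\perp$. The basis projection $p$ gives the spin system with $H_x=\Lambda(L_{\{x\}})$.

Direct multiplication shows that $UJ=JU$. So $U$ defines a Bogoliubov automorphism of $\CAR(L)$ of finite propagation. Lemma~\ref{lem:normal}(1) holds for self-dual algebras with the same proof, using Araki's theorem that quasi-free states with covariances $A_1,A_2$ are quasi-equivalent if and only if $A_1^{1/2}-A_2^{1/2}$ is Hilbert--Schmidt \cite[Theorem~1]{Ar}. By \eqref{eq:difference}, the proof of Proposition~\ref{prop:invertible} applies unchanged. It gives an isomorphism from $\A_\CC$ onto this spin system.
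\end{proof}

\section{Anomaly is the eta invariant}\label{sec:final}

The two sides of the identity
\[
 \an_{\A_V}=Z_V^{\,\epsilon_d}
\]
are built from different data. The left side uses only von Neumann algebras on $\RR^d$ and the global action of $G$. It involves no gauge field, current or Hamiltonian, and it depends only on the net in one half-space. The right side is a spectral invariant of manifolds of dimension $d+2$. The free-field description is used to compute the left side, but is not part of its definition. This is why the conclusions survive isomorphisms that are not quasi-free.

In four spacetime dimensions, nothing is lost by using framed manifolds when $G$ is compact and simply connected. The space $B^{\tp}G$ is then $3$-connected, and so is the cofibre of the unit map of $M\mathrm{Spin}$. Since also $\Omega_5^{\mathrm{Spin}}=\Omega_6^{\mathrm{Spin}}=0$, the map
\[
 \Omega_6^{\fr}(B^{\tp}G;\ZZ/m)\longrightarrow\Omega_6^{\mathrm{Spin}}(B^{\tp}G;\ZZ/m)
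\]
is onto. By \eqref{eq:index} and Lemma~\ref{lem:finite}, the $G$-net $\A_V$ therefore determines the mod $m$ index on every six-dimensional spin $\ZZ/m$-manifold with a $G$-bundle. These indices encode the whole anomaly, local and global.

\begin{rmk}[Remaining problems]\label{rmk:remaining}
We have not computed the anomaly on classes of infinite order for infinite discrete groups. Our isomorphisms have strictly bounded spread, and we do not treat decaying tails.

Gravitational terms are detected only through torsion. For example, Theorem~\ref{thm:main} shows that $n$ Weyl fermions can form a spin system only if $n$ is a multiple of the order of $e_\CC$ on $\pi^s_{d+2}$. This order is $12$ for $d=1$, matching the bound of $24$ Majorana fermions in \cite{DH}, and $240$ for $d=5$. For $d\equiv1\pmod4$ one expects that no $n\ge1$ is possible. We do not prove this, nor do we recover the mixed gravitational term $\Tr_VX$ for $d=3$. Both would follow from an extension of Definition~\ref{def:an} and Theorem~\ref{thm:main} from framed to spin manifolds.
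\end{rmk}

\begin{thebibliography}{CGT}
\bibitem[Ad]{Ad} J.~F. Adams, \emph{On the groups $J(X)$. IV}, Topology 5 (1966).
\bibitem[AW]{AW} L. Alvarez-Gaum\'e and E. Witten, \emph{Gravitational anomalies}, Nuclear Phys. B 234 (1984).
\bibitem[Ar]{Ar} H. Araki, \emph{On quasifree states of CAR and Bogoliubov automorphisms}, Publ. RIMS 6 (1970/71).
\bibitem[ANW]{ANW} P. Arrighi, V. Nesme and R. Werner, \emph{Unitarity plus causality implies localizability}, J. Comput. System Sci. 77 (2011).
\bibitem[APS]{APS} M.~F. Atiyah, V.~K. Patodi and I.~M. Singer, \emph{Spectral asymmetry and Riemannian geometry. I--III}, Math. Proc. Cambridge Philos. Soc. 77--79 (1975--76).
\bibitem[BG]{BG} J.~C. Becker and D.~H. Gottlieb, \emph{The transfer map and fiber bundles}, Topology 14 (1975).
\bibitem[BK]{BK} M. Bischoff and P. Karmakar, \emph{Anomalies for compact simple Lie groups via $G$-kernels for loop group nets}, arXiv:2610.23321.
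\bibitem[Bo]{Bo} R.~P. Boas, \emph{Entire functions}, Academic Press, 1954.
\bibitem[CK]{CK} A. Connes and M. Karoubi, \emph{Caract\`ere multiplicatif d'un module de Fredholm}, $K$-Theory 2 (1988).
\bibitem[CGT]{CGT} A. Czajka, R. Geiko and R. Thorngren, \emph{Anomalies on the lattice, homotopy of quantum cellular automata, and a spectrum of invertible states}, arXiv:2512.02105.
\bibitem[DF]{DF} X. Dai and D.~S. Freed, \emph{$\eta$-invariants and determinant lines}, J. Math. Phys. 35 (1994).
\bibitem[DH]{DH} C.~L. Douglas and A.~G. Henriques, \emph{Topological modular forms and conformal nets}, Proc. Sympos. Pure Math. 83 (2011).
\bibitem[EN]{EN} D.~V. Else and C. Nayak, \emph{Classifying symmetry-protected topological phases through the anomalous action of the symmetry on the edge}, Phys. Rev. B 90 (2014).
\bibitem[Fe]{Fe} M. Feshbach, \emph{The Segal conjecture for compact Lie groups}, Topology 26 (1987).
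\bibitem[FH]{FH} D.~S. Freed and M.~J. Hopkins, \emph{Reflection positivity and invertible topological phases}, Geom. Topol. 25 (2021).
\bibitem[FM]{FM} D.~S. Freed and R.~B. Melrose, \emph{A mod $k$ index theorem}, Invent. Math. 107 (1992).
\bibitem[HR]{HR} N. Higson and J. Roe, \emph{Analytic $K$-homology}, Oxford University Press, 2000.
\bibitem[JSY]{JSY} K. Jensen, E. Shaverin and A. Yarom, \emph{'t Hooft anomalies and boundaries}, arXiv:1710.07299.
\bibitem[JY1]{JY1} M. Ji and B. Yang, \emph{Quantum cellular automata: the group, the space, and the spectrum}, arXiv:2602.16572.
\bibitem[JY2]{JY2} M. Ji and B. Yang, \emph{$K$-theoretic obstructions to linearizing QCA representations}, arXiv:2606.19657.
\bibitem[JST]{JST} C. Jones, N. Sopenko and R. Thorngren, \emph{Quantum cellular automata and invertible phases of matter}, arXiv:2608.26456.
\bibitem[KX]{KX} A. Kapustin and S. Xu, \emph{Anomalies, higher symmetries, and homotopy theory I}, arXiv:2610.19004.
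\bibitem[Li]{Li} R. Liu, \emph{Anomalies in quantum spin systems and Nielsen--Ninomiya type theorems}, arXiv:2602.13948.
\bibitem[Lu]{Lu} M. Ludewig, \emph{Quantum cellular automata are a coarse homology theory}, arXiv:2603.10501.
\bibitem[PS]{PS} R.~T. Powers and E. St\o rmer, \emph{Free states of the canonical anticommutation relations}, Comm. Math. Phys. 16 (1970).
\bibitem[PrS]{PrS} A. Pressley and G. Segal, \emph{Loop groups}, Oxford University Press, 1986.
\bibitem[Se]{Se} G. Segal, \emph{Categories and cohomology theories}, Topology 13 (1974).
\bibitem[Su]{Su} C.~E. Sutherland, \emph{Cohomology and extensions of von Neumann algebras. I, II}, Publ. RIMS 16 (1980).
\bibitem[TPF]{TPF} R. Thorngren, J. Preskill and L. Fidkowski, \emph{Chiral lattice gauge theories from symmetry disentanglers}, arXiv:2601.04304.
\bibitem[TW]{TW} R. Thorngren and Y. Wang, \emph{Anomalous symmetries end at the boundary}, arXiv:2012.15861.
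\bibitem[Wa]{Wa} J.~B. Wagoner, \emph{Delooping classifying spaces in algebraic $K$-theory}, Topology 11 (1972).
\bibitem[We]{We} C.~A. Weibel, \emph{The $K$-book}, American Mathematical Society, 2013.
\bibitem[Wi]{Wi} E. Witten, \emph{An $\SU(2)$ anomaly}, Phys. Lett. B 117 (1982).
\bibitem[WY]{WY} E. Witten and K. Yonekura, \emph{Anomaly inflow and the $\eta$-invariant}, arXiv:1909.08775.
\bibitem[Ze]{Ze} E.~C. Zeeman, \emph{A proof of the comparison theorem for spectral sequences}, Proc. Cambridge Philos. Soc. 53 (1957).
\end{thebibliography}

\end{document}
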